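\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{xcolor}
\usepackage[colorlinks,linkcolor=black!75!red,citecolor=blue]{hyperref}
\usepackage[amsmath,thmmarks,hyperref]{ntheorem}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}

\theorembodyfont{\upshape}
\theoremsymbol{\ensuremath{\blacklozenge}}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\theoremstyle{nonumberplain}
\theoremsymbol{\ensuremath{\blacksquare}}
\newtheorem{proof}{Proof}

\newcommand\bC{\mathbb C}
\newcommand\bG{\mathbb G}
\newcommand\bH{\mathbb H}
\newcommand\bZ{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cI{\mathcal I}
\newcommand\cO{\mathcal O}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Irr}{\operatorname{Irr}}
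\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

\numberwithin{equation}{section}

\title{Inner rigidity of compact quantum groups\\ and the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Let $G_q$, $0<q<1$, be the Drinfeld--Jimbo deformation of a compact simple Lie group of rank at least two. We prove that the Fourier coefficients of a bounded conjugation-invariant functional on $C(G_q)$ converge exponentially fast, on each coset of the root lattice, as one moves away from the walls of the Weyl chamber. The bound depends on the functional only through its norm.

  This gives a quantum counterpart of the theorems of Lafforgue--de la Salle and Haagerup--de Laat. For semisimple $G$, the tensor category $\Rep(G_q)$ and the associated complex quantum group have the approximation property if and only if all simple factors of $G$ have rank one. In particular, an amenable discrete quantum group can fail the central approximation property.

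  As a concrete instance, the quantum automorphism group of the Higman--Sims graph has an exact reduced $C^*$-algebra without the operator approximation property.
\end{abstract}

\section*{Introduction}

Chirvasitu and Patri \cite{CP} study compact quantum groups as dynamical objects, acted upon by their own automorphisms. They prove that the automorphism group of a compact matrix quantum group is a Lie group, and that it is compact when the fusion rules are those of a simple compact Lie group. Among their motivations are the link between inner automorphisms and representation theory, and the passage from classical to quantum automorphisms. Here we follow both leads by considering the one quantum symmetry that every compact quantum group has: its action on itself by conjugation. For $q$-deformed Lie groups of higher rank this action turns out to be extremely rigid, quite unlike the action of the classical automorphism group.

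The invariant measures for conjugation are the {\it central} functionals. They are described by functions on the set of irreducible representations, and they carry much of the analytic theory, because their multiplier norms depend only on the representation category \cite{DFY,PV}. The basic question is whether the point mass at the identity can be approximated by central functionals with finitely many non-zero Fourier coefficients. On a classical compact group, Fej\'er kernels do this. The weakest of the standard forms of such an approximation is the {\it central approximation property}, modeled on the approximation property (AP) of Haagerup and Kraus \cite{HK}. Daws, Krajczok and Voigt showed that it is equivalent to the AP of the representation category and to the AP of the Drinfeld double \cite{DKV1,DKV2}.

Proving that the AP fails is difficult even for groups. The case of $SL(3,\mathbb R)$ and $SL(3,\bZ)$, raised in \cite{HK}, was settled by Lafforgue and de la Salle \cite{LS}, and that of all higher rank simple Lie groups with finite center by Haagerup and de Laat \cite{HL}. The Drinfeld double of $G_q$ is a quantization of the complex semisimple group $G_\bC$, so it is natural to ask for the same dichotomy there.

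Three results were available. In rank one, De Commer, Freslon and Yamashita \cite{DFY} proved central weak amenability, which is stronger than the central AP. In higher rank, Arano \cite{Ara18,Ara17} proved central property (T), which excludes approximation by {\it positive} functionals. Closest to the present work, Arano, de Laat and Wahl \cite{ALW} proved that for simple $G$ with trivial center every completely bounded central multiplier has a limit at infinity. That theorem also holds in rank one, so it cannot by itself obstruct the AP. To our knowledge, neither the AP nor weak amenability of $\Rep(G_q)$ had been decided for any simple $G$ of higher rank. We show that both fail for all of them.

The overall scheme, in which one compares the values of a multiplier at neighboring points of the Weyl chamber and sums the errors along a path to infinity, is Lafforgue's \cite{Laf,LS}. The comparison itself is obtained in a different way. The proofs for groups restrict to subgroups of rank two and rely on harmonic analysis specific to those subgroups. Our argument treats all root systems at once, including $B_2$ and $G_2$. It rests on the fact that conjugation by a simple reflection, which for $q=1$ is an isometry of $C(G)$, survives for $q<1$ as a partially defined homomorphism that preserves central functionals but makes certain norms arbitrarily small.

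The sections are arranged as follows.

Section~\ref{se.prel} fixes notation and recalls what we need about central multipliers and $q$-deformations.

Section~\ref{se.main} contains the main result, Theorem~\ref{th.main}: in higher rank, the Fourier coefficients of a bounded central functional converge exponentially fast away from the walls, uniformly over the unit ball.

In Section~\ref{se.appl} we draw the consequences. There is a continuous function on $G_q$ that equals $1$ at the identity although every term of its Fourier series vanishes there (Corollary~\ref{cor.fejer}). Theorem~\ref{th.ap} determines which $q$-deformed semisimple groups have the central AP, and Corollary~\ref{cor.sun} does the same for all compact quantum groups with the fusion rules of $SU(n)$, $n\ge3$.

Section~\ref{se.hs} is about the quantum automorphism group of the Higman--Sims graph. Using the case $B_2$ of the main theorem, we show that its operator algebras fail the operator approximation properties (Theorem~\ref{th.hs}). The earlier exact $C^*$-algebras of this kind that we know of, beginning with those of \cite{LS}, are built from groups.

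\section{Preliminaries}\label{se.prel}

Our reference for compact quantum groups is \cite{NT}. For such a quantum group $\bG$ we write $\cO(\bG)$ for the underlying Hopf $*$-algebra, $\varepsilon$ for its counit, and $C_r(\bG)\subseteq L^\infty(\bG)$ for the reduced $C^*$-algebra and the von Neumann algebra.

A linear functional $\omega$ on $\cO(\bG)$ is {\it central} if $(\omega\otimes\id)\Delta=(\id\otimes\omega)\Delta$. This is the same as invariance under the conjugation coaction $f\mapsto f_{(2)}\otimes S(f_{(1)})f_{(3)}$. It also means that $(\id\otimes\omega)(u)=\varphi(u)1$ for every irreducible representation $u$, where $\varphi:\Irr(\bG)\to\bC$. We call $\varphi$ the {\it symbol} of $\omega$. Every function on $\Irr(\bG)$ is the symbol of a unique central functional.

Let $M(\bG)$ be the space of those symbols $\varphi$ for which $T_\varphi=(\omega\otimes\id)\Delta$ extends to a normal completely bounded map on $L^\infty(\bG)$, with the norm $\norm{\varphi}_{cb}=\norm{T_\varphi}_{cb}$. The norm-closed span in $M(\bG)^*$ of the evaluations $\varphi\mapsto\varphi(u)$ is a predual $M(\bG)_*$ of $M(\bG)$.

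\begin{definition}
  The discrete dual $\widehat\bG$ has the {\it central AP} if the constant function $1$ lies in the weak$^*$ closure of the finitely supported functions in $M(\bG)$. It is {\it centrally weakly amenable} if $1$ is the pointwise limit of a bounded net of finitely supported functions in $M(\bG)$.
\end{definition}

On bounded sets pointwise and weak$^*$ convergence agree, so the second property implies the first. If $\cO(\bH)\subseteq\cO(\bG)$ is a Hopf $*$-subalgebra, then restriction $M(\bG)\to M(\bH)$ is contractive and its adjoint sends evaluations to evaluations. It is therefore weak$^*$ continuous, and both properties pass from $\widehat\bG$ to $\widehat\bH$. We will also use the following results.

\begin{itemize}
\item The space $M(\bG)$, its norm and its weak$^*$ topology depend only on the $C^*$-tensor category $\Rep(\bG)$, and the central AP of $\widehat\bG$ is the AP of that category (\cite[Proposition 6.1]{PV}, \cite[Lemma 8.6]{DKV1}).
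\item $\widehat\bG$ has the central AP if and only if its Drinfeld double has the AP as a locally compact quantum group \cite{DKV2}.
\end{itemize}

Now let $G$ be a simply connected compact simple Lie group, with simple roots $\alpha_i$, fundamental weights $\varpi_i$, weight lattice $P$, dominant weights $P^+$ and root lattice $Q$. We write $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$ and $\rho=\sum_i\varpi_i$, and recall that $2\rho\in Q$. Fix $0<q<1$, let short roots have squared length $2$, and set $q_i=q^{(\alpha_i,\alpha_i)/2}$. As in \cite[\S2.4]{NT}, the Hopf $*$-algebra $U_q(\mathfrak g)$ has generators $E_i$, $F_i$, $K_i^{\pm1}$ with
\begin{equation*}
  \Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i.
\end{equation*}
A {\it module} will be a finite-dimensional unitary weight module, with $K_i$ acting by $q_i^{\lambda_i}$ on vectors of weight $\lambda$. The irreducible modules are the $V_\lambda$, $\lambda\in P^+$, with unit highest weight vectors $\xi_\lambda$.

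The algebra $\cO(G_q)$ is spanned by the matrix coefficients $u_{v,w}(X)=\langle Xw,v\rangle$ of modules, which satisfy
\begin{equation*}
  u_{v,w}u_{v',w'}=u_{v\otimes v',w\otimes w'},\qquad \norm{u_{v,w}}\le\norm v\norm w,\qquad u_{v,Tw}=u_{T^*v,w}
\end{equation*}
for module maps $T$. The quantum group $G_q$ is coamenable, so there is a single $C^*$-completion $C(G_q)$ and $\varepsilon$ is a state on it. We put
\begin{equation*}
  z^\lambda=u_{\xi_\lambda,\xi_\lambda},\qquad z_i=z^{\varpi_i},\qquad\text{so that}\qquad z^\lambda z^\mu=z^{\lambda+\mu}.
\end{equation*}
If $\omega$ is central with symbol $\varphi:P^+\to\bC$, then
\begin{equation}\label{eq:hat}
  \omega(u_{v,w})=\langle\widehat\omega w,v\rangle,
\end{equation}
where $\widehat\omega$ is the module endomorphism acting by $\varphi(\lambda)$ on the $\lambda$-isotypic component. In particular $\varphi(\lambda)=\omega(z^\lambda)$.

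Two further standard facts will be needed. First, let $(e_s)$ be an orthonormal basis of weight vectors in a module and $u_{st}=u_{e_s,e_t}$. The matrix $(u_{st})$ is unitary, and $(u_{st}^*)$ becomes unitary after conjugation by a positive diagonal matrix. Hence there are numbers $\theta_{st}>0$ with $\theta_{ss}=1$ such that
\begin{equation}\label{eq:unit}
  \sum_s u_{st}^*u_{st}=1\quad\text{for all }t,\qquad \sum_t\theta_{st}\,u_{st}^*u_{st}=1\quad\text{for all }s.
\end{equation}

Second, for every module $V$ there is a module automorphism $\sigma$ of $V\otimes V$ such that, for $v$ of weight $\lambda$ and $w$ of weight $\mu$,
\begin{equation}\label{eq:braid}
  \sigma(v\otimes w)=\sum_{\beta\ge0}\sigma_\beta(v\otimes w),\qquad \sigma_\beta(v\otimes w)\in V(\mu+\beta)\otimes V(\lambda-\beta).
\end{equation}
Here $V(\cdot)$ denotes a weight space and $\beta$ runs over the non-negative integer combinations of simple roots. Moreover, $\sigma_{\alpha_i}(v\otimes w)$ is $E_iw\otimes F_iv$ times a scalar, which is non-zero because $q\ne1$. Depending on conventions, $\sigma$ is the braiding defined by the universal $R$-matrix or its inverse; see \cite[Chapter 7]{Jan} or \cite[\S2.6]{NT}.

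\section{Central functionals in higher rank}\label{se.main}

In this section $G$ is simply connected and simple of rank at least two. For $\lambda\in P^+$ we measure the distance to the walls by
\begin{equation*}
  m(\lambda)=\min_i\lambda_i.
\end{equation*}

\begin{theorem}\label{th.main}
  There are constants $C,\delta>0$, depending only on $G$ and $q$, with the following property. For every bounded central functional $\omega$ on $C(G_q)$, with symbol $\varphi$, there is a function $\varphi_\infty:P/Q\to\bC$ such that
  \begin{equation*}
    \abs{\varphi(\lambda)-\varphi_\infty(\lambda+Q)}\le Ce^{-\delta m(\lambda)}\norm\omega\qquad\text{for all }\lambda\in P^+.
  \end{equation*}
\end{theorem}

The main task is to compare $\varphi(\lambda)$ with $\varphi(\lambda+\alpha_j)$. We therefore fix a vertex $j$ of the Dynkin diagram together with a vertex $i$ {\it adjacent} to it. The existence of $i$ is our only use of the rank assumption. Set $p=q_j$, let $\eta\in V_{\varpi_j}$ be the unit vector obtained by normalizing $F_j\xi_{\varpi_j}$, and put
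\begin{equation*}
  y=u_{\xi_{\varpi_j},\eta},\qquad y'=u_{\eta,\xi_{\varpi_j}},\qquad D=-p^{-1}yy'.
\end{equation*}
The vector $\xi_{\varpi_i}$ is killed by $F_j$ and fixed by $K_j$. Consequently $z_iy$ and $yz_i$ are both equal to $u_{\xi,\eta'}$, where $\xi=\xi_{\varpi_i+\varpi_j}$ and $\eta'$ is the normalization of $F_j\xi$. The same reasoning applies to $y'$, so
\begin{equation}\label{eq:comm}
  z_iy=yz_i,\qquad z_iy'=y'z_i.
\end{equation}

We first construct the substitute for conjugation by the simple reflection $s_i$. It is a normalized fragment of Lusztig's braid group action \cite{Lus}. For a module $V$ let $V^+=\ker E_i$. If $v\in V^+$ has weight $\lambda$ and $n=\lambda_i$, then $n\ge0$ and $\norm{F_i^nv}=\gamma_n\norm v$ for a number $\gamma_n>0$ depending only on $n$. Setting $\tau v=\gamma_n^{-1}F_i^nv$ defines an isometry $\tau:V^+\to V$ which sends vectors of weight $\lambda$ to vectors of weight $s_i\lambda$. Let $\cA\subseteq\cO(G_q)$ be the span of all $u_{v,w}$ with $v,w\in V^+$, for all modules $V$. It contains the elements $z^\lambda$, and it contains $y$ and $y'$ because $E_i$ commutes with $F_j$.

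\begin{lemma}\label{le.theta}
  The space $\cA$ is a subalgebra, and $\Theta(u_{v,w})=u_{\tau v,\tau w}$ defines an algebra homomorphism $\Theta:\cA\to\cO(G_q)$. Every central functional $\omega$ satisfies $\omega\circ\Theta=\omega|_\cA$.
\end{lemma}
\begin{proof}
  The maps $\tau$ commute with module maps. Hence, in the Peter--Weyl decomposition $\cO(G_q)=\bigoplus_\lambda\overline{V_\lambda}\otimes V_\lambda$, we have $\cA=\bigoplus_\lambda\overline{V_\lambda^+}\otimes V_\lambda^+$, and $\Theta$ is the well-defined map $\bigoplus_\lambda\overline\tau\otimes\tau$.

  Let $v\in V^+$ and $v'\in(V')^+$ have weights $\lambda$ and $\lambda'$, with $n=\lambda_i$ and $n'=\lambda_i'$. Then $E_i(v\otimes v')=0$, so $\cA$ is a subalgebra. All coefficients that occur on expanding $F_i^{n+n'}(v\otimes v')$ are positive, and the only surviving terms are multiples of $F_i^nv\otimes F_i^{n'}v'$. Comparing norms gives $\tau(v\otimes v')=\tau v\otimes\tau v'$, so $\Theta$ is multiplicative.

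  Finally, $\langle\widehat\omega\tau w,\tau v\rangle=\langle\tau\widehat\omega w,\tau v\rangle=\langle\widehat\omega w,v\rangle$, and the last claim follows from \eqref{eq:hat}.
\end{proof}

The norms of the elements $z_i^ny$ stay bounded below, as one sees by restricting to the copy of $SU_p(2)$ attached to $j$, on which $z_i=1$. The next result is thus a strong failure of $\Theta$ to be isometric. It is false for $q=1$.

\begin{proposition}\label{pr.decay}
  We have $\norm{\Theta(z_i^ny)}\to0$ as $n\to\infty$.
\end{proposition}
\begin{proof}
  Put $\zeta=\Theta(z_i)$ and $Y=\Theta(y)$. These are contractions, and they commute by \eqref{eq:comm} and Lemma~\ref{le.theta}. Consider
  \begin{equation*}
    \cI=\Big\{f\in C(G_q)\ \Big|\ \sup_n\Big\Vert\sum_{k=0}^{n-1}(\zeta^*)^kf^*f\zeta^k\Big\Vert<\infty\Big\}.
  \end{equation*}
  If $f^*f\le\sum_l c_lf_l^*f_l$ for finitely many $f_l\in\cI$ and $c_l>0$, then $f\in\cI$. In particular $\cI$ is a left ideal. It is also stable under right multiplication by any element that commutes with $\zeta$. Since $\sum_{k<n}(\zeta^*)^k(1-\zeta^*\zeta)\zeta^k\le1$, it contains every $f$ for which $f^*f$ is dominated by a multiple of $1-\zeta^*\zeta$.

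  It is enough to prove that $Y\in\cI$. Indeed, the positive elements $(\zeta^*)^kY^*Y\zeta^k=Y^*(\zeta^*)^k\zeta^kY$ decrease with $k$, so it will follow that $n\norm{\zeta^nY}^2$ is bounded.

  Let $V=V_{\varpi_i}$, and choose an orthonormal basis of weight vectors beginning with $e_1=\xi_{\varpi_i}$ and $e_2=\tau e_1$. With $u_{st}=u_{e_s,e_t}$ we have $\zeta=u_{22}$. As $F_ke_1=0$ for $k\ne i$, the weight of every $e_t$ with $t\ge3$ is strictly lower than the weight $\varpi_i-\alpha_i$ of $e_2$.

  \medskip

  {\bf (1):} {\it $u_{s2}\in\cI$ and $u_{2s}\in\cI$ for $s\ne2$.} By \eqref{eq:unit}, both $u_{s2}^*u_{s2}$ and $\theta_{2s}u_{2s}^*u_{2s}$ are at most $1-\zeta^*\zeta$.

  \medskip

  {\bf (2):} {\it $u_{1s}u_{2t}\in\cI$ unless $(s,t)=(1,2)$.} For $t\ne2$ this follows from (1) because $\cI$ is a left ideal, and for $s=t=2$ because $\cI\zeta\subseteq\cI$. Let then $s\ge3$ and $t=2$. We apply the identity $u_{\sigma^*v,w}=u_{v,\sigma w}$ to $v=e_1\otimes e_2$ and $w=e_s\otimes e_2$. The weight space containing $v$ is spanned by $e_1\otimes e_2$ and $e_2\otimes e_1$, so the identity reads
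  \begin{equation}\label{eq:rtt}
    A\,u_{1s}u_{22}+B\,u_{2s}u_{12}=u_{e_1\otimes e_2,\,\sigma(e_s\otimes e_2)},
  \end{equation}
  where $A=\langle\sigma(e_1\otimes e_2),e_1\otimes e_2\rangle$ and $B$ is another scalar. We have $A\ne0$, because $E_ie_2\otimes F_ie_1$ is a non-zero multiple of $e_1\otimes e_2$.

  By \eqref{eq:braid}, the vector $\sigma(e_s\otimes e_2)$ is a combination of vectors $e_k\otimes e_l$ in which the weight of $e_l$ is at most that of $e_s$. Thus $l\ge3$, and the right hand side of \eqref{eq:rtt} is a combination of products $u_{1k}u_{2l}\in\cI$. Since also $u_{2s}u_{12}\in\cI$, we get $u_{1s}u_{22}\in\cI$.

  \medskip

  {\bf (3):} {\it Let $\mu=2\varpi_i-\alpha_i$. Then $u_{\xi_\mu,w}\in\cI$ for all $w\in V_\mu$ orthogonal to $\xi_\mu$.} The vector $e_1\otimes e_2-q_ie_2\otimes e_1$ has weight $\mu$ and is killed by all $E_k$, so it generates a copy of $V_\mu$ in $V\otimes V$. The projection of $e_1\otimes e_2$ onto this copy is a non-zero multiple of $\xi_\mu$. Hence $u_{\xi_\mu,w}$ is a multiple of $u_{e_1\otimes e_2,w}$. The vector $w$ has no component of weight $\mu$ and is therefore orthogonal to $e_1\otimes e_2$, so (2) applies.

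  \medskip

  {\bf (4):} {\it $Y\in\cI$.} Because $i$ and $j$ are adjacent, $\mu_j=-\langle\alpha_i,\alpha_j^\vee\rangle\ge1$, and so $\mu'=\mu-\varpi_j$ is dominant. We have $\tau\xi_{\varpi_j}=\xi_{\varpi_j}$, whence
  \begin{equation*}
    z^{\mu'}Y=u_{\xi_{\mu'}\otimes\xi_{\varpi_j},\,\xi_{\mu'}\otimes\tau\eta}=u_{\xi_\mu,w_0}.
  \end{equation*}
  Here $w_0$ is the projection of $\xi_{\mu'}\otimes\tau\eta$ onto the copy of $V_\mu$ generated by $\xi_{\mu'}\otimes\xi_{\varpi_j}$. It lies in the weight space of $\mu-s_i\alpha_j\ne\mu$. By (3) we get $z^{\mu'}Y\in\cI$, and hence $z^\mu Y\in\cI$.

  Now the second identity in \eqref{eq:unit}, for the highest weight row of $V_\mu$, gives
  \begin{equation*}
    Y^*Y=(z^\mu Y)^*(z^\mu Y)+\sum_w\theta_w\,(u_{\xi_\mu,w}Y)^*(u_{\xi_\mu,w}Y),
  \end{equation*}
  where $w$ runs over an orthonormal weight basis of $\xi_\mu^\perp$ and $\theta_w>0$. Each $u_{\xi_\mu,w}Y$ lies in $\cI$, by (3) and because $Y$ commutes with $\zeta$. Therefore $Y\in\cI$.
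\end{proof}

Taking powers of a single element $\Theta(z_i^ND)$ of small norm will turn this qualitative statement into an exponential estimate. To relate powers of $D$ to differences of Fourier coefficients, we need a computation in rank one. The entries of the fundamental representation $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of $SU_p(2)$ satisfy
\begin{equation*}
  ab=pba,\qquad ac=pca,\qquad bd=pdb,\qquad bc=cb,\qquad da=1+p^{-1}bc.
\end{equation*}
Put $R=-p^{-1}bc$, $x=p^2$ and $\Pi=\prod_{k\ge1}(1-x^k)>0$. The recursion in the next proof could also be extracted from the description of matrix coefficients by little $q$-Jacobi polynomials \cite{Koo}, but it is shorter to derive it from centrality.

\begin{lemma}\label{le.rank1}
  Let $\psi$ be a central functional on $\cO(SU_p(2))$ and set $h(k,r)=\psi(R^ka^r)$. For all $r\ge0$ and $n\ge1$,
  \begin{equation*}
    \abs{h(0,r)-h(0,r+2)}\le\Pi^{-2}\sum_{k=1}^nx^{n-k}\abs{h(k,r+2(n-k))}.
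  \end{equation*}
\end{lemma}
\begin{proof}
  Regard the generators $E$ and $K$ of $U_p(\mathfrak{sl}_2)$ as functionals, with $E$ rescaled so that $E(b)=1$. Set
  \begin{equation*}
    \partial=(\id\otimes E)\Delta,\quad\kappa=(\id\otimes K)\Delta,\qquad\partial'=(E\otimes\id)\Delta,\quad\kappa'=(K\otimes\id)\Delta.
  \end{equation*}
  Then $\kappa$ and $\kappa'$ are algebra automorphisms, $\partial(fg)=\partial(f)g+\kappa(f)\partial(g)$, and likewise for $\partial'$ and $\kappa'$. The values of these maps on $(a,b,c)$ are
  \begin{equation*}
    \partial:(0,a,0),\qquad\kappa:(pa,p^{-1}b,pc),\qquad\partial':(c,d,0),\qquad\kappa':(pa,pb,p^{-1}c).
  \end{equation*}
  Write $[k]=1+x+\dots+x^{k-1}$. For $f=c^kb^{k+1}a^{r+1}$ the commutation relations give
  \begin{align*}
    \partial f&=[k+1]\,(bc)^ka^{r+2},\\
    \partial'f&=x^{-k}[k+1]\,(bc)^k(da)a^r+p\,[r+1]\,(bc)^{k+1}a^r.
  \end{align*}
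  Centrality implies $\psi(\partial f)=\psi(\partial'f)$. Substituting $bc=-pR$ and $da=1-R$, and using $[k+1]+x^{k+1}[r+1]=[k+r+2]$, we obtain
  \begin{equation}\label{eq:rec}
    h(k,r)=x^k\,h(k,r+2)+\frac{1-x^{k+r+2}}{1-x^{k+1}}\,h(k+1,r)\qquad(k,r\ge0).
  \end{equation}

  The case $k=0$ expresses $h(0,r)-h(0,r+2)$ as a multiple of $h(1,r)$. After $n-1$ further rounds of applying \eqref{eq:rec} to every term, we have
  \begin{equation*}
    h(0,r)-h(0,r+2)=\sum_{k\ge1,\ l\ge0,\ k+l=n}W_{k,l}\,h(k,r+2l),
  \end{equation*}
  where $W_{k,l}\ge0$ is a sum over sequences of $n$ steps, each of which increases one of the two arguments. In any such sequence, the steps that increase the first argument together contribute a factor of at most $\Pi^{-1}$. The other $l$ steps occur at values $1\le k_1\le\dots\le k_l$ of the first argument. These values determine the sequence, and the steps contribute $x^{k_1+\dots+k_l}$. Therefore
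  \begin{equation*}
    W_{k,l}\le\Pi^{-1}\sum_{1\le k_1\le\dots\le k_l}x^{k_1+\dots+k_l}=\frac{\Pi^{-1}x^l}{(1-x)\cdots(1-x^l)}\le\Pi^{-2}x^l,
  \end{equation*}
  which proves the lemma.
\end{proof}

We can now carry out the comparison.

\begin{proposition}\label{pr.step}
  There is an integer $N\ge1$, depending only on $G$, $q$ and $j$, such that
  \begin{equation*}
    \abs{\varphi(\lambda)-\varphi(\lambda+\alpha_j)}\le\Pi^{-2}x^n\norm\omega
  \end{equation*}
  for all bounded central $\omega$ with symbol $\varphi$, all $n\ge1$ and all $\lambda\in P^+$ with $m(\lambda)\ge(N+3)n$.
\end{proposition}
\begin{proof}
  Since $\Theta(z_i^ND)=-p^{-1}\Theta(z_i^Ny)\Theta(y')$, Proposition~\ref{pr.decay} allows us to choose $N$ with
  \begin{equation}\label{eq:N}
    \norm{\Theta(z_i^ND)}\le x/2.
  \end{equation}
  Let $\lambda$ be as in the statement and $r=\lambda_j$. The entries of the Cartan matrix are at least $-3$, so $\lambda+l\alpha_j$ is dominant for $0\le l\le n$. Let $\psi$ be the central functional on $\cO(SU_p(2))$ whose symbol is $\varphi(\lambda+l\alpha_j)$ at the highest weight $r+2l$, for $0\le l\le n$, and is zero elsewhere. In the notation of Lemma~\ref{le.rank1},
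  \begin{equation*}
    h(0,r)=\varphi(\lambda),\qquad h(0,r+2)=\varphi(\lambda+\alpha_j).
  \end{equation*}

  Fix $1\le k\le n$ and put $\nu=\lambda+n\alpha_j-2k\varpi_j$. This weight is dominant, with $\nu_j=r+2(n-k)$ and $\nu_i\ge Nn\ge Nk$. We claim that
  \begin{equation}\label{eq:transfer}
    h(k,r+2(n-k))=\omega(D^kz^\nu).
  \end{equation}
  The restriction map $\cO(G_q)\to\cO(SU_p(2))$ attached to $j$ sends $y$, $y'$ and $z^\nu$ to $b$, $c$ and $a^{\nu_j}$. It thus sends $D^kz^\nu$ to $R^ka^{\nu_j}$. Furthermore, $D^kz^\nu$ is a multiple of $u_{v,w}$ for two vectors $v,w$ of weight $\lambda+(n-k)\alpha_j$ in the module $V_{\varpi_j}^{\otimes2k}\otimes V_\nu$. By \eqref{eq:hat}, it suffices to check that $\widehat\omega$ and $\widehat\psi$ agree on that weight space.

  The top weight of the module is $\lambda+n\alpha_j$. An irreducible summand that meets the weight space in question therefore has highest weight $\lambda+l\alpha_j$ with $n-k\le l\le n$. The intersection is spanned by a power of $F_j$ applied to the highest weight vector, so it lies in an irreducible $SU_p(2)$-module of highest weight $r+2l$. Both operators act on it by $\varphi(\lambda+l\alpha_j)$, and \eqref{eq:transfer} follows.

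  By \eqref{eq:comm} we have $D^kz^\nu=(z_i^ND)^kz^{\nu-Nk\varpi_i}$. The image of the last factor under $\Theta$ is a matrix coefficient at unit vectors, hence a contraction. Lemma~\ref{le.theta} and \eqref{eq:N} now give
  \begin{equation*}
    \abs{\omega(D^kz^\nu)}=\abs{\omega\big(\Theta(z_i^ND)^k\,\Theta(z^{\nu-Nk\varpi_i})\big)}\le(x/2)^k\norm\omega.
  \end{equation*}
  Inserting this into Lemma~\ref{le.rank1} by means of \eqref{eq:transfer} gives the result, because $\sum_{k\ge1}2^{-k}=1$.
\end{proof}

\begin{proof}[of Theorem~\ref{th.main}]
  Applying Proposition~\ref{pr.step} to every $j$, we find $C_0,\delta,m_0>0$ such that
  \begin{equation*}
    \abs{\varphi(\lambda)-\varphi(\lambda+\alpha_j)}\le C_0e^{-\delta m(\lambda)}\norm\omega
  \end{equation*}
  for all $j$ whenever $m(\lambda)\ge m_0$. Any $\beta\in Q$ is a finite signed sum of simple roots, and adding or subtracting a simple root changes $m$ by at most $3$. So there are constants $C_\beta$ and $m_\beta$, independent of $\omega$, with
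  \begin{equation}\label{eq:beta}
    \abs{\varphi(\lambda)-\varphi(\lambda+\beta)}\le C_\beta e^{-\delta m(\lambda)}\norm\omega\qquad\text{whenever }m(\lambda)\ge m_\beta.
  \end{equation}

  Take $\beta=2\rho$, and note that $m(\lambda+2n\rho)=m(\lambda)+2n$. Summing a geometric series shows that $\lim_n\varphi(\lambda+2n\rho)$ exists for every $\lambda\in P^+$. When $m(\lambda)\ge m_{2\rho}$, the limit differs from $\varphi(\lambda)$ by at most $C_{2\rho}(1-e^{-2\delta})^{-1}e^{-\delta m(\lambda)}\norm\omega$. By \eqref{eq:beta} for general $\beta$, it depends only on the coset $\lambda+Q$, and we call it $\varphi_\infty(\lambda+Q)$. The weights with $m(\lambda)<m_{2\rho}$ are covered by enlarging the constant, since $\abs{\varphi(\lambda)}=\abs{\omega(z^\lambda)}\le\norm\omega$.
\end{proof}

\begin{remark}
  The theorem gives no rate along the walls of the chamber. For $G$ replaced by its adjoint form, convergence there is known from \cite{ALW}. The applications below use only the ray through $2\rho$.
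\end{remark}

\section{Applications to approximation properties}\label{se.appl}

We begin with a consequence that can be stated without multipliers. Denote by $f_\lambda\in\cO(G_q)$ the $\lambda$-isotypic component of $f\in C(G_q)$.

\begin{corollary}\label{cor.fejer}
  Let $G$ be simply connected and simple of rank at least two. There is an $f\in C(G_q)$ such that $\omega(f)=\lim_n\varphi(2n\rho)$ for every bounded central functional $\omega$ with symbol $\varphi$. In particular, $\varepsilon(f)=1$ whereas $\varepsilon(f_\lambda)=0$ for all $\lambda\in P^+$.
\end{corollary}
\begin{proof}
  The bounded central functionals form a weak$^*$ closed subspace of $C(G_q)^*$. This subspace is isometrically the dual of $C(G_q)/Z$, where $Z$ is its preannihilator. By Theorem~\ref{th.main}, the sequence $z^{2n\rho}$ is Cauchy in $C(G_q)/Z$. Let $f$ be any lift of its limit. The counit has symbol $1$, while $g\mapsto\varepsilon(g_\lambda)$ is a bounded central functional whose symbol is supported at $\lambda$.
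\end{proof}

\begin{remark}
  The group $\Aut(G_q)$ is compact and has finite orbits on $P^+$, by \cite{CP}. Using coamenability and averaging over this group, one sees that $\varepsilon$ is a weak$^*$ limit of $\Aut(G_q)$-invariant states with finite Fourier support. By Corollary~\ref{cor.fejer}, invariance under quantum conjugation makes such an approximation impossible, even if both positivity and boundedness of the net are given up.
\end{remark}

For a compact connected semisimple Lie group $G$, the quantum group $G_q$ is defined as usual. One takes the product of the deformations of the simple factors of the universal cover, and keeps the modules whose weights lie in the weight lattice of $G$.

\begin{theorem}\label{th.ap}
  Let $G$ be a compact connected semisimple Lie group and $0<q<1$. The following are equivalent:
  \begin{enumerate}
  \item[(i)] every simple factor of $G$ has rank one;
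  \item[(ii)] $\widehat{G_q}$ is centrally weakly amenable;
  \item[(iii)] $\widehat{G_q}$ has the central AP, that is, $\Rep(G_q)$ has the AP;
  \item[(iv)] the Drinfeld double of $G_q$ has the AP.
  \end{enumerate}
\end{theorem}
\begin{proof}
  The dual of $SU_q(2)$ is centrally weakly amenable by \cite{DFY}. This property passes to finite products, by taking tensor products of multipliers, and to Hopf $*$-subalgebras. Hence (i) implies (ii). That (ii) implies (iii), and that (iii) is equivalent to (iv), was recalled in Section~\ref{se.prel}.

  Suppose that (i) fails. Let $L$ be a simple factor of rank at least two of the universal cover, and $H$ its adjoint form. Then $\cO(H_q)$ is a Hopf $*$-subalgebra of $\cO(G_q)$, so it is enough to show that $\widehat{H_q}$ fails the central AP.

  Averaging over the center of $L$ gives a contractive projection $\mathcal E:C(L_q)\to C(H_q)$, which kills the isotypic components indexed by weights outside $Q$. For $\varphi\in M(H_q)$, the functional $\omega=\varepsilon\circ T_\varphi\circ\mathcal E$ on $C(L_q)$ is central and has norm at most $\norm\varphi_{cb}$. (This passage from multipliers to bounded functionals is also the starting point of \cite{ALW}.) Its symbol is the extension of $\varphi$ by zero.

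  By Theorem~\ref{th.main}, the evaluations at $2n\rho$ therefore converge {\it in norm} in $M(H_q)^*$. Their limit $\varphi\mapsto\lim_n\varphi(2n\rho)$ belongs to $M(H_q)_*$, so it is weak$^*$ continuous. It vanishes on finitely supported functions and takes the value $1$ on the constant function $1$. Thus (iii) fails.
\end{proof}

Since $\widehat{G_q}$ is amenable, the theorem shows that amenability of a discrete quantum group does not imply the central AP. A fortiori, the AP does not imply the central AP.

\begin{remark}
  The functional constructed in the proof vanishes on all multipliers that tend to zero at infinity, so $1$ is not in the weak$^*$ closure of those either. It plays the role of the weak$^*$ continuous invariant mean in the property $(\mathrm T^*)$ of Haagerup, Knudby and de Laat \cite{HKL}.
\end{remark}

In type $A$ the result can be phrased in terms of fusion rules and a single dimension.

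\begin{corollary}\label{cor.sun}
  Let $\bG$ be a compact quantum group with the fusion rules of $SU(n)$, $n\ge3$. Then $\widehat\bG$ has the central AP if and only if the fundamental representation of $\bG$ has quantum dimension $n$.
\end{corollary}
\begin{proof}
  By the theorem of Kazhdan and Wenzl \cite{KW} in its unitary form \cite{Jor} (see also \cite{NY}), $\Rep(\bG)$ is unitarily monoidally equivalent to $\Rep(SU_q(n))$ for some $0<q\le1$, with the associativity twisted by a $3$-cocycle on the grading group $P/Q$. The fundamental representation has quantum dimension $n$ exactly when $q=1$.

  If $q=1$, the quantum dimensions are the classical dimensions of the representations of $SU(n)$. The category is then amenable, so it has the AP \cite{PV}. If $q<1$, the twist does not affect the degree zero subcategory. Hence $\cO(\bG)$ has a Hopf $*$-subalgebra with representation category $\Rep(PSU_q(n))$, and Theorem~\ref{th.ap} applies.
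\end{proof}

\section{A quantum automorphism group without the approximation property}\label{se.hs}

The algebra $C(G_q)$ is nuclear, so the rigidity found above does not show in its own approximation properties. For quantum groups of Kac type it does, and there is a well-known such quantum group with a representation category of higher rank.

Let $X$ be the Higman--Sims graph, the strongly regular graph with parameters $(100,22,0,6)$. Its quantum automorphism group $\bG_X$, in the sense of \cite{Ban}, is the compact matrix quantum group generated by a universal $100\times100$ matrix of projections whose rows and columns are partitions of unity and which commutes with the adjacency matrix of $X$. Like every quantum permutation group, it is of Kac type. We quote the following description of its representations.

\begin{proposition}[\cite{Jae,Kup,Ban}]\label{pr.hs}
  The category $\Rep(\bG_X)$ is unitarily monoidally equivalent to $\Rep(SO(5)_q)$ for $q=(\sqrt5-1)/2$.
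\end{proposition}

To explain the attribution: by Banica \cite{Ban}, the intertwiners of $\bG_X$ form the planar subalgebra of the spin planar algebra generated by the adjacency matrix. Jaeger's spin model \cite{Jae}, in the form given by Kuperberg \cite{Kup}, identifies this with the shaded planar algebra of the spin representation $S$ of $U_q(\mathfrak{so}_5)$. In our normalization $S$ has quantum dimension $q^4+q^2+q^{-2}+q^{-4}=10$. The three summands of $S\otimes\overline S$ have quantum dimensions $1$, $22$ and $77$, and correspond to the eigenspaces of the adjacency matrix.

Recall that a $C^*$-algebra has the {\it operator approximation property} (OAP) if its identity map is a limit of finite rank maps in the stable point-norm topology. The weak$^*$ OAP of a von Neumann algebra is defined in the same way, using normal maps and the stable point-weak$^*$ topology \cite{HK}.

\begin{theorem}\label{th.hs}
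  The discrete dual of $\bG_X$ does not have the AP. The $C^*$-algebra $C_r(\bG_X)$ is exact and does not have the OAP, and the finite von Neumann algebra $L^\infty(\bG_X)$ does not have the weak$^*$ OAP.
\end{theorem}
\begin{proof}
  By Theorem~\ref{th.ap} for $G=SO(5)$, together with Proposition~\ref{pr.hs} and monoidal invariance, the dual of $\bG_X$ fails the central AP. For the dual of a compact quantum group of Kac type, the central AP is equivalent to the AP \cite{DKV1}. By Kraus and Ruan \cite{KR}, the AP is in turn equivalent both to the OAP of the reduced $C^*$-algebra and to the weak$^*$ OAP of the von Neumann algebra.

  Finally, exactness of the reduced $C^*$-algebra is invariant under unitary monoidal equivalence \cite{VV}, and $C(SO(5)_q)$ is nuclear.
\end{proof}

\begin{remark}
  The fusion rules of $\bG_X$ are those of the simple adjoint group $SO(5)$, so the only Hopf $*$-subalgebras of $\cO(\bG_X)$ are $\bC$ and the whole algebra. The failure of the AP is therefore not inherited from a discrete subgroup, or from any proper discrete quantum subgroup.
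\end{remark}

\end{document}
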